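\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\vol}{vol}

\title{Non-resonant Cantor sets with sums of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C_a$ be the central Cantor set of ratio $a$. Peres and Shmerkin proved that $C_a+C_b$ has dimension one if $\log b/\log a$ is irrational and $\dim(C_a)+\dim(C_b)>1$, and conjectured that it has positive Lebesgue measure. We prove this whenever $a$ is algebraic and $1/a$ is neither a Pisot nor a Salem number, in particular for every rational $a$ with $1/a\notin\ZZ$. No further condition is placed on $b$, and the convolution of the natural measures has an $L^2$ density after any dilation of one factor. The same method shows that the Bernoulli convolution with any rational parameter in $(1/2,1)$ is absolutely continuous.
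\end{abstract}

\maketitle

\section{Introduction and statement of results}

Marstrand's theorem makes two assertions about a typical projection of a planar set. The projection keeps as much dimension as it can, and it has positive length if the set has dimension greater than one. For sets of dynamical origin, the first assertion can now often be verified in a prescribed direction. The second is harder, because the arguments that compute dimension lose a subexponential factor. In this paper we overcome this loss for products of Cantor sets, under an explicit algebraic condition on one of the contraction ratios.

For $0<a<1/2$ let $\mu_a$ be the law of $(1-a)\sum_{j\ge0}\omega_ja^j$, where the $\omega_j$ are independent and uniform in $\{0,1\}$. Its support is the central Cantor set $C_a$, of Hausdorff dimension $\log2/\log(1/a)$. The main theorem of Peres and Shmerkin \cite{PS} states that
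\begin{equation}\label{eq:PS}
\dim(C_a+C_b)=\min(\dim(C_a)+\dim(C_b),1)\qquad\text{if }\log b/\log a\notin\QQ .
\end{equation}
They conjectured \cite[Section 5]{PS} that $C_a+C_b$ has positive Lebesgue measure $\leb$ when, in addition, the dimensions add up to more than one.

Call $a\in(0,1)$ \textbf{admissible} if it is algebraic and $1/a$ is neither a Pisot nor a Salem number. In other words, either $1/a$ is not an algebraic integer, or it has another conjugate of modulus greater than one. A rational $a$ is admissible unless $1/a$ is an integer.

\begin{theorem}\label{th:main}
Suppose that $\log b/\log a$ is irrational and $\dim(C_a)+\dim(C_b)>1$. If $a$ is admissible, then
\[
\leb(C_a+sC_b)>0\qquad\text{for every }s\ne0 .
\]
Moreover, the image of $\mu_a\times\mu_b$ under $(x,y)\mapsto x+sy$ has a density in $L^2$, whose norm is bounded for $s$ in any compact subset of $\RR\setminus\{0\}$.
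\end{theorem}

For example, $C_{2/7}+C_{1/4}$ has positive measure; here the dimensions add up to about $1.05$. The theorem is false if admissibility is omitted; see Proposition \ref{prop:null}.

The rest of this section describes earlier work and further results. Section \ref{sec:sparse} contains a counting estimate for sparse sums in a local field. Theorem \ref{th:main} is proved in Section \ref{sec:main}, and the other results in Section \ref{sec:remaining}. Section \ref{sec:remarks} lists what remains open.

\subsection{Background}

The dimension theory around \eqref{eq:PS} is now well developed. Nazarov, Peres and Shmerkin \cite{NPS} proved the analogous formula for the correlation dimension of the convolution. Hochman and Shmerkin \cite{HS} treated invariant measures, and Shmerkin \cite{Sh19} treated all $L^q$ dimensions with $q>1$. The exact overlaps conjecture on the line was settled in \cite{OA1,KK1}. Such results do not decide absolute continuity. Indeed, it is shown in \cite{NPS} that if $1/a$ and $1/b$ are both Pisot, then the measure in Theorem \ref{th:main} is singular for a dense $G_\delta$ set of $s$.

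Solomyak \cite{So} and Peres and Solomyak \cite{PSo} obtained positive measure for almost all parameters. Shmerkin \cite{Sh14} and Shmerkin and Solomyak \cite{SS} reduced the exceptional set of ratios $a$ to one of Hausdorff dimension zero. Their argument needs power Fourier decay, which is not known for rational ratios, and their exceptional set might contain every rational number. Thickness arguments do give intervals in explicit sums, but they cover only part of the region $\dim(C_a)+\dim(C_b)>1$.

Two recent papers prove absolute continuity for prescribed convolutions. Algom, Rodriguez Hertz and Wang \cite{ARW} do so when one factor is self-conformal and not conjugate to a linear system. Jin and Sahlsten \cite{JS} treat self-similar factors under Diophantine conditions and a dimension threshold. For instance, they construct a set of dimension $1-\e/2$ whose sum with every self-similar set of dimension greater than $\e$ has positive measure. To our knowledge, Theorem \ref{th:main} gives the first explicit values of $a$ for which the conjecture of Peres and Shmerkin holds for all $b$.

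\subsection{Further results}

Theorem \ref{th:main} extends to other self-similar sets, with no separation condition.

\begin{theorem}\label{th:general}
Let $K,K'\subset\RR$ be the attractors of $\{ax+t_i\}_{i=1}^n$ and $\{r_i'x+t_i'\}_{i=1}^{n'}$. Suppose that $a$ is admissible, $\log|r_1'|/\log a$ is irrational, and $\dim(K)+\dim(K')>1$. Then $\leb(K+sK')>0$ for every $s\neq0$.
\end{theorem}

Peres and Shmerkin also made a stronger conjecture, about intersections of $C_a\times C_b$ with lines in every non-principal direction. We prove it for admissible $a$, and observe that it fails in general.

\begin{theorem}\label{th:slices}
Under the hypotheses of Theorem \ref{th:main}, for every $s\ne0$ there is a set of $t$ of positive measure for which
\[
\dim\{(x,y)\in C_a\times C_b: x+sy=t\}=\dim(C_a)+\dim(C_b)-1 .
\]
\end{theorem}

\begin{prop}\label{prop:null}
$\leb(C_{1/3}+sC_{1/4})=0$ for a dense $G_\delta$ set of $s>0$.
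\end{prop}

Our method also applies to the Bernoulli convolution $\nu_a$, the law of $\sum_{j\ge0}\pm a^j$ with independent fair signs.

\begin{theorem}\label{th:bernoulli}
Let $a\in(1/2,1)$ be algebraic, and suppose it is not a root of a nonzero polynomial with coefficients in $\{-1,0,1\}$. Then $\nu_a$ has a density in $L^2$. In particular, this holds for every rational $a\in(1/2,1)$.
\end{theorem}

Explicit absolutely continuous examples were found by Garsia \cite{Ga}, Varj\'u \cite{Va}, and Kittle and Kogler; see \cite{KK2} for the current state. The rational ones among them are all close to $1$. In the other direction, singular examples with $1/a$ not Pisot appear in \cite{OA2}.

\section{A counting estimate for sparse sums}\label{sec:sparse}

Fix an admissible $\lam$. Admissibility means that $\QQ(\lam)$ has a place $v$, different from the given real embedding, with
\[
r:=|\lam|_v<1 .
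\]
Let $F$ be the completion at $v$. It is $\RR$ or $\mathbb{C}$ with the usual modulus, or a finite extension of $\QQ_p$ with the absolute value extending the $p$-adic one. In this section, balls $B(x,t)$ are closed balls in $F$. We use Liouville's inequality in the following form: a nonzero value at $\lam$ of an integer polynomial of degree at most $n$ and height at most $H$ has absolute value at least $(He^{n+1})^{-C}$ at every place, where $C=C(\lam)$.

The \textbf{weight} of an integer sequence $(d_j)$ on a set $I$ is $\sum_{j\in I}|d_j|$. The number of sequences of length $n$ and weight at most $Q$ is at most
\begin{equation}\label{eq:count}
\bigl(2e(1+n/Q)\bigr)^Q .
\end{equation}
A sequence is \textbf{$(\delta,N)$-sparse} if its weight on any $N$ consecutive indices is at most $\delta N$. Let
\[
V_n=V_n(\delta,N)=\Bigl\{\sum_{0\le j<n}d_j\lam^j:\ (d_j)\text{ is $(\delta,N)$-sparse}\Bigr\}.
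\]
This is a set of numbers; we do not count multiplicities.

\begin{prop}\label{prop:sparse}
There is $\delta=\delta(\lam)\in(0,1)$, with $1/\delta$ an integer, such that for every fixed $N$,
\[
\sup_{x\in F}\#\bigl(V_n\cap B(x,r^n)\bigr)=e^{o(n)} .
\]
\end{prop}

This is a low-entropy relative of the theorems of Hochman \cite{Ho} and Shmerkin \cite{Sh19}, and we follow their strategy of showing that large fibers force approximate translation invariance. We give a full proof because rational $\lam$ requires a $p$-adic field. Two standard facts are needed. The second is a form of Bourgain's uniformization \cite{Bo}.

\begin{lemma}\label{lem:LO}
Let $d_1,\dots,d_k\in F$ satisfy $A^{-1}\le|d_u|_v\le A$, and let $\omega_1,\dots,\omega_k$ be independent and uniform in $\{0,1\}$. Then $\sum_u\omega_ud_u$ lies in a given ball of radius $t$ with probability at most $C_A(k^{-1/2}+t)$.
\end{lemma}

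\begin{proof}
If $F$ is archimedean we may assume $t<1/(4A)$. At least half of the real parts, or half of the imaginary parts, have modulus at least $1/(2A)$, and the Littlewood--Offord inequality of Erd\H{o}s \cite{Er} applies.

Otherwise fix a basis of $F$ over $\QQ_p$. For $k'\ge k/C_A$ of the $d_u$, one and the same coordinate has the same valuation, of size $O_A(1)$. Condition on the other bits. The event then confines a sum $\sum\omega_ub_u$, with $k'$ units $b_u\in\ZZ_p$, to one residue class modulo $p^j$, where $p^{-j}\le C_At$. By Fourier inversion and H\"older's inequality, its probability is at most
\[
p^{-j}\sum_{h\bmod p^j}|\cos(\pi h/p^j)|^{k'}\le p^{-j}+C/\sqrt{k'} .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tree}
Given $c,\Gamma>0$, there are $c_1>0$ and $A\ge1$ such that the following holds for large $n$. If $\D\subset B(0,\Gamma)$ is $r^n$-separated and $\#\D\ge e^{cn}$, then there are integers $0\le t_1<\dots<t_q\le n$ with $q\ge c_1n$, and a map $\zeta:\{0,1\}^q\to\D$, such that
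\[
A^{-1}r^{t_i}\le|\zeta(\omega)-\zeta(\omega')|_v\le Ar^{t_i}
\]
whenever $\omega$ and $\omega'$ first differ in the $i$th bit.
\end{lemma}

\begin{proof}
Let the cells of generation $j$ be the dyadic cubes of side $2^{-Tj}$, or the balls of radius $p^{-Tj}$. We use the $O(n/T)$ generations of size between $1$ and $r^n$. Losing a factor $O_T(1)$, assume that $\D$ lies in one coarsest cell and has at most one point in each finest cell.

Now go through the generations from fine to coarse. In each cell keep at least a quarter of the occupied children, no two of them adjacent. Then use dyadic pigeonholing to make the number of children the same in all surviving cells. This loses a factor $O(T)$ per generation, so $e^{cn/2}$ points survive if $T$ is large. A cell has $e^{O(T)}$ children, so branching occurs in at least $c_1n$ generations. Keep two children in each of these generations.
\end{proof}

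\begin{proof}[Proof of Proposition \ref{prop:sparse}]
If $2L\ge N$, a sparse sequence of length $2L$ has weight at most $4\delta L$. By \eqref{eq:count} we can fix $\delta$, depending only on $r$, so that
\begin{equation}\label{eq:delta}
\#V_{2L}\le r^{-L/8}\qquad\text{whenever }2L\ge N .
\end{equation}
Fix $N$ and let $\Gamma=N/(1-r)$, so that $|z|_v\le\Gamma(1-r^n)$ on $V_n$. Put $f_n(x)=\#(V_n\cap B(x,\Gamma r^n))$. Since $V_{l+n}\subset V_l+\lam^lV_n$,
\begin{equation}\label{eq:sub}
f_{l+n}(x)\le\sum_{z\in V_l\cap B(x,\Gamma r^l)}f_n\bigl(\lam^{-l}(x-z)\bigr).
\end{equation}
Hence $\beta=\lim_n n^{-1}\log\max f_n$ exists, and $\max f_n\ge e^{\beta n}$. We assume $\beta>0$ and derive a contradiction.

\medskip\noindent\textbf{Approximate invariance.}
Let $X_n(\eta)=\{x:f_n(x)\ge e^{(\beta-\eta)n}\}$, a nonempty compact subset of $B(0,2\Gamma)$. Let $M_n(\eta)$ be the least number of balls of radius $r^n$ that cover it, and set
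\[
\alpha=\lim_{\eta\downarrow0}\limsup_{n\to\infty}n^{-1}\log M_n(\eta).
\]
Then $M_n(\eta)\le e^{\alpha n+o(n)}$ along any sequence with $n\to\infty$ and $\eta\to0$, and equality holds along some such sequence. We work along the latter.

By Liouville's inequality there is an integer $R_0$ such that $V_l$ is $r^{R_0l}$-separated for large $l$. Write each index of our sequence as $l+n$, where $n\ge R_0l$ and $l$ is as large as possible.

The sum in \eqref{eq:sub} has at most $e^{\beta l+o(n)}$ terms, each at most $e^{\beta n+o(n)}$. So if $x\in X_{l+n}(\eta)$, at least $e^{\beta l-o(n)}$ of the terms are at least $e^{\beta n-o(n)}$. Thus there is $\eta'\to0$ such that $x\in X_l(\eta')$, and $\lam^{-l}(x-z)\in X_n(\eta')$ for at least $e^{\beta l-o(n)}$ of the points $z$ in \eqref{eq:sub}.

Since $M_l(\eta')\le e^{\alpha l+o(n)}$, there is $x_0$ such that covering $X=X_{l+n}(\eta)\cap B(x_0,r^l)$ requires at least $e^{\alpha n-o(n)}$ balls of radius $r^{l+n}$. Define
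\begin{gather*}
Y=\lam^{-l}(X-x_0)+B(0,r^n),\qquad Y'=X_n(\eta')+B(0,r^n),\\
\D_0=\lam^{-l}(V_l-x_0)\cap B(0,\Gamma+1).
\end{gather*}
Writing $\vol$ for Haar measure, we have $\vol(Y')\le e^{o(n)}\vol(Y)$. Also $\#\D_0\le e^{\beta l+o(n)}$, and each point of $Y$ lies in $Y'+z$ for at least $e^{\beta l-o(n)}$ points $z\in\D_0$. By averaging, there is $\D\subset\D_0$ with $\#\D\ge e^{\beta l-o(n)}$ such that
\[
\vol(Y\cap(Y'+z))\ge e^{-o(n)}\vol(Y)\qquad\text{for all }z\in\D .
\]

Let $\nu$ be any probability measure on $\D$. Cauchy--Schwarz gives $\|1_{Y'}*\nu\|_2^2\ge e^{-o(n)}\|1_{Y'}\|_2^2$. By Plancherel's theorem and Jensen's inequality, the same holds with $\nu^{*k}$ in place of $\nu$, for any fixed $k$. Since $\|1_{Y'}*\nu^{*k}\|_1=\|1_{Y'}\|_2^2$, there is $y$ with $1_{Y'}*\nu^{*k}(y)\ge e^{-o(n)}$. Consequently, if $Z$ has law $\nu^{*k}$, then
\begin{equation}\label{eq:lower}
\EE\,\#\bigl(V_n\cap B(y-Z,(\Gamma+1)r^n)\bigr)\ge e^{\beta n-o(n)} .
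\end{equation}

\medskip\noindent\textbf{A measure that violates \eqref{eq:lower}.}
The set $\D$ is $r^n$-separated and $l\asymp n$, so Lemma \ref{lem:tree} applies and provides $c_1$ and $A$. Let $L$ be a large constant and $k=\lfloor r^{-L/2}\rfloor$. After freezing some bits, we may assume that the windows $[t_i-L,t_i+L)$ are disjoint and contained in $[0,n]$, and that $q\ge c_1n/(3L)$. Let $\nu$ be the image of the uniform measure under $\zeta$. For independent uniform $\omega^1,\dots,\omega^k\in\{0,1\}^q$, put
\[
Z_i=\sum_{u=1}^k\zeta(\omega^u_1,\dots,\omega^u_i,0,\dots,0),\qquad
G(t,i)=\#\bigl(V_t\cap B(y-Z_i,(\Gamma+1)r^t)\bigr).
\]
The left side of \eqref{eq:lower} is $\EE\,G(n,q)$.

Condition on the bits with index less than $i$. Then $Z_i-Z_{i-1}=\lam^{t_i}\sum_u\omega_i^ud_u$, with fixed $d_u$ satisfying $A^{-1}\le|d_u|_v\le A$. A point counted by $G(t_i+L,i)$ has the form $z+\lam^{t_i-L}z'$ with $z\in V_{t_i-L}$ and $z'\in V_{2L}$, and
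\[
|z-(y-Z_{i-1})|_v\le(\Gamma+r^{2L}+Ar^{L/2})\,r^{t_i-L}.
\]
For large $L$, therefore, $z$ is counted by $G(t_i-L,i-1)$. By Lemma \ref{lem:LO}, a given pair $(z,z')$ contributes with probability at most $Cr^{L/4}$, where $C$ does not depend on $L$. Using \eqref{eq:delta} we obtain, for large $L$,
\[
\EE\,G(t_i+L,i)\le\EE\,G(t_i-L,i-1).
\]

Outside the windows we argue as for \eqref{eq:sub}. For $\e=\beta c_1/6$ this gives $G(t+j,i)\le C_\e e^{(\beta+\e)j}G(t,i)$. Take $L$ so large that also $C_\e\le e^{\beta L}$. Then
\[
\EE\,G(n,q)\le C_\e^{q+1}e^{(\beta+\e)(n-2Lq)}\le e^{\beta L}e^{(\beta-\beta c_1/6)n},
\]
which contradicts \eqref{eq:lower}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We begin with an outline. Following \cite{Sh14}, set aside every $k$th digit of $\mu_a$, and let $\lam=a^k$. These digits damp the Fourier transform by a factor $e^{-cw(\xi)}$, where $w(\xi)$ roughly counts the $j$ for which $\lam^j\xi$ is far from an integer. The rest of the convolution, $\rho$, still has correlation dimension one. That is, the integral of $|\widehat\rho\,|^2$ over $|\xi|\le\lam^{-n}$ is $e^{o(n)}$. This would suffice if $w(\xi)$ were comparable to $\log|\xi|$, but no such bound is known.

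We show instead that the integral of $|\widehat\rho\,|^2$ over \emph{all} frequencies with $w(\xi)\le w$ is $e^{o(w)}$. Frequencies are coded by paths in a tree, as in the Erd\H{o}s--Kahane argument (see \cite{PSS}). A consequence of the Subspace Theorem shows that the times at which a path branches can be specified at cost $e^{o(w)}$. Stretches on which a path accumulates weight quickly have total length $O(w)$, and there we use the correlation dimension. On the other stretches a path has few choices. If it had many, we could superpose shifted copies of them and contradict Proposition \ref{prop:sparse}.

We prove a general criterion, which also yields Theorem \ref{th:bernoulli}. Write $\|x\|$ for the distance from $x$ to $\ZZ$, and set
\[
\widehat\rho(\xi)=\int e^{2\pi i\xi x}\,d\rho(x),\qquad\Cor(\rho,t)=(\rho\times\rho)\{|x-x'|\le t\}.
\]

\begin{theorem}\label{th:criterion}
Let $\lam<1/2$ be admissible. Let $Z_0,Z_1,\dots$ be independent real random variables with $|Z_j|\le A$, and let $\rho_i$ be the law of $\sum_{j\ge0}\lam^jZ_{i+j}$. Suppose that, for some function $\phi(m)=o(m)$,
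\begin{equation}\label{eq:hyp}
\Cor(\rho_i,\lam^m)\le\lam^me^{\phi(m)}\qquad\text{for all }i\ge0,\ m\ge1 .
\end{equation}
Then for every $\kappa>0$,
\[
\int_\RR|\widehat{\rho_0}(\xi)|^2\exp\Bigl(-\kappa\sum_{j\ge0}\|\lam^j\xi\|^2\Bigr)d\xi\le C(\lam,\kappa,A,\phi)<\infty .
\]
\end{theorem}

\noindent\textit{Proof of Theorem \ref{th:criterion}.}

\medskip\noindent\textbf{Notation and remarks.}
We keep $v$, $r$ and $\delta$ from Section \ref{sec:sparse}; $|\cdot|$ is the ordinary absolute value. Partitioning $\RR$ into intervals of length $t$ and using Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
\sup_z(\rho\times\rho)\{|x-x'-z|\le Ht\}\le C(H+1)\Cor(\rho,t).
\end{equation}
Hence $\Cor(\rho,t)$ is comparable to $\iint e^{-\pi(x-x')^2/t^2}d\rho\,d\rho$. It also follows that $\Cor(\rho,t)$ changes by a bounded factor if mass is moved by $O(t)$.

Define the parent of an integer $k$ to be $\lfloor\lam k+1/2\rfloor$. The parent map is nondecreasing and onto, and each integer has at most $1+1/\lam$ children. A \textbf{path} of length $n$ is an integer sequence $U=(U_j)_{j\le n}$ in which $U_{j-1}$ is the parent of $U_j$, and $U_j=0$ for $j\le0$. Its truncations are called its \textbf{vertices}. Since $\lam<1/2$, every integer is the endpoint $U_n$ of a unique path for all large $n$. If $U_i>U_i'$, then $U_j>U_j'$ for all $j\ge i$. With $\tau=1/(2-2\lam)\in(1/2,1)$, induction gives
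\begin{equation}\label{eq:shadow}
|y-U_j|\le\tau\quad\Longrightarrow\quad|\lam^iy-U_{j-i}|\le\tau\quad\text{for all }i\ge0 .
\end{equation}

Let $P(x)=\sum_{i=0}^Dp_ix^i$ be the minimal polynomial of $\lam$ over $\ZZ$, and let $B=\sum|p_i|$. The \textbf{carries} of $U$ are the integers
\[
c_j=\sum_{i=0}^Dp_iU_{j-i}.
\]
By \eqref{eq:shadow}, $|c_j|\le B$. The weight of $U$ on a set means the weight of its carries there, and $w(U)$ is its total weight.

Suppose $|\xi-U_n|\le1/2$, and put $y_j=\lam^{n-j}\xi$. If $\|y_{j-i}\|<\min(1-\tau,1/B)$ for $0\le i\le D$, then $U_{j-i}$ is the integer nearest to $y_{j-i}$, so $|c_j|<1$ and $c_j=0$. Therefore
\begin{equation}\label{eq:weight}
w(U)\le C(\lam)\sum_{j\ge0}\|\lam^j\xi\|^2 .
\end{equation}

Let $S_t(U)=\sum_{j\le t}c_j\lam^j$ and $g=-\lam P'(\lam)\ne0$. We claim that, with constants depending only on $\lam$,
\begin{equation}\label{eq:twoplaces}
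S_t(U)=g\lam^tU_t+O(\lam^t)\ \text{ in }\RR,\qquad|S_t(U)|_v\le Cr^t .
\end{equation}
Indeed, $P(\lam)=0$ gives
\[
S_t(U)=-\lam^t\sum_{u=0}^{D-1}U_{t-u}\sum_{i>u}p_i\lam^{i-u},
\]
and $U_{t-u}=\lam^uU_t+O(1)$. This proves the first estimate. It also proves the second when $v$ is finite. If $v$ comes from a conjugate $\lam'\ne\lam$, then the coefficient of $U_t$ vanishes, because
\[
\sum_u\lam^u\sum_{i>u}p_i(\lam')^{i-u}=\lam'\,\frac{P(\lam')-P(\lam)}{\lam'-\lam}=0 .
\]

\medskip\noindent\textbf{Application of the Subspace Theorem.}
We use the following theorem of Evertse \cite[Theorem 2]{Ev}. Let $\mathcal S$ be a finite set of places of a number field, containing the archimedean places and $v$. Normalize the absolute values $\|\cdot\|_u$ so that the product formula holds. For each $M$ and $\e>0$ there is $c>0$ such that any algebraic integers $x_1,\dots,x_M$ of the field, with no vanishing nonempty subsum, satisfy
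\begin{equation}\label{eq:evertse}
\|x_1+\dots+x_M\|_v\prod_{i=1}^M\prod_{u\in\mathcal S}\|x_i\|_u\ge cH^{-\e}\max_i\|x_i\|_v .
\end{equation}
Here $H$ is the largest modulus of a conjugate of one of the $x_i$. Our use of it resembles the treatment of lacunary series by Corvaja and Zannier \cite{CZ}.

\begin{lemma}\label{lem:dioph}
There is an integer $R=R(\lam)\ge5$ such that for every $M$ there is $m_0(M)$ with the following property. If two paths of length $n$ first differ at time $i$, and if $m\ge m_0(M)$ and $i+Rm\le n$, then their carries differ at no fewer than $M$ times in $(i+m,i+Rm]$.
\end{lemma}

\begin{proof}
Say $U_i>U_i'$, and put $d_j=c_{i+j}-c'_{i+j}$. If $U_j-U_j'=1$ throughout $[i,i+2m]$, then $d_j=P(1)\ne0$ for $D\le j\le2m$, and we are done. Otherwise $U_j-U_j'\ge2$ for some $j\le i+2m$. For $t=i+Rm$, \eqref{eq:shadow} then gives $\lam^t(U_t-U_t')\ge(2-2\tau)\lam^{i+2m}$. By \eqref{eq:twoplaces}, for large $m$ the number $X=\sum_{j=0}^{Rm}d_j\lam^j$ satisfies
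\begin{equation}\label{eq:X}
|X|\ge c\lam^{2m},\qquad|X|_v\le Cr^{Rm}.
\end{equation}

Suppose the conclusion fails. Then $X$ is the sum of $x_0=\sum_{j=0}^md_j\lam^j$ and fewer than $M$ monomials $d_j\lam^j$. Delete vanishing subsums until none is left. Some terms survive, since $X\ne0$.

Choose a positive integer $q$ with $q\lam$ integral, and choose $\mathcal S$ so that $q$ and $\lam$ are $\mathcal S$-units. Apply \eqref{eq:evertse}, with $\e=1/R$, to the surviving terms multiplied by $q^{Rm}$. The product over $\mathcal S$ is $O(1)$ for a monomial and $e^{O(m)}$ for $x_0$, and $H^\e\le e^{O(m)}$. These implied constants depend only on $\lam$. So each surviving term $x$ satisfies
\[
|x|_v\le C(M,R)\,e^{C_1m}r^{Rm},\qquad C_1=C_1(\lam).
\]
Increase $C_1$ so that Liouville's inequality gives $|x_0|_v\ge e^{-C_1m}$ if $x_0\neq0$, and fix $R\ge5$ with $e^{C_1}r^{R/2}<1$. For large $m$ we get $|x|_v<r^{Rm/2}<e^{-C_1m}$. Thus $x_0$ does not survive, and every surviving monomial has $j\ge Rm/2-O(1)$. Hence $|X|\le C\lam^{Rm/2}$, contradicting \eqref{eq:X}.
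\end{proof}

\noindent\textbf{Locating the branching times.}
If $U$ belongs to a family $\F$ of paths, call $j$ a \textbf{branching time} of $U$ in $\F$ if some member of $\F$ first differs from $U$ at time $j$.

\begin{lemma}\label{lem:positions}
For every $\e>0$ there are $N_0$ and $C$ such that, for all $n,w\ge1$, the paths of length $n$ and weight at most $w$ can be partitioned into at most $Ce^{\e w}$ families with the following property. The branching times of any path in its family are covered by at most $\e w+1$ disjoint intervals $[j,j+N_0)$, and the path has positive weight on each of these intervals that is contained in $[1,n]$.
\end{lemma}

\begin{proof}
Take $M$ large and $m_0=m_0(M)$. Then take $M'\ge M$ large in terms of $m_0$, and let $N_0=Rm_0(2M')+1$.

Consider a vertex at time $j-1$, where $[j,j+N_0)\subset[1,n]$. By Lemma \ref{lem:dioph}, all paths through it with weight less than $M'$ on $[j,j+N_0)$ pass to the same child. Call this the \emph{default} child. At vertices where this rule selects nothing, choose the default child arbitrarily.

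Given $U$, set $j_0=1-N_0$. Let $j_k$ be the first time $j\ge j_{k-1}+N_0$ at which $U_j$ is not the default child. This defines $j_1<\dots<j_q$. The path has weight at least $M'$ on each $[j_k,j_k+N_0)$ contained in $[1,n]$, so $q\le w/M'+1$.

We now encode $j_k$. Let $U^*$ be the path that follows $U$ up to time $j_{k-1}+N_0-1$ and takes default children afterwards. It first differs from $U$ at $j_k$. Mark the times $j_{k-1}$ and $n+1$, and all times in between at which $U^*$ has a nonzero carry. Let $\ell<j_k\le\ell'$ be consecutive marks. We record
\begin{itemize}
\item the number $u_k$ of marks in $(j_{k-1},j_k)$;
\item the number $h_k=\min(j_k-\ell,\ell'-j_k)$, and which side attains the minimum.
\end{itemize}
These data and $U^*$ determine $j_k$. Let the families consist of the paths with the same record. By induction on $k$, a member of the family of $U$ can first differ from $U$ only in one of the intervals $[j_k,j_k+N_0)$.

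It remains to count the records. We have $\sum u_k\le w$. To bound the $h_k$, let $\Sigma$ consist of $j_1,\dots,j_q$ together with every $M$th time at which $U$ has a nonzero carry. Then $\#\Sigma\le2w/M+1$.

Consider the pairs $(k,m)$ with $m\in\{m_0,Rm_0,R^2m_0,\dots\}$ and $Rm<h_k$. For such a pair the carries of $U^*$ vanish on $(j_k+m,j_k+Rm]$, so this interval meets $\Sigma$ by Lemma \ref{lem:dioph}. Hence the gaps of $\Sigma$ inside $[j_k,j_k+Rm]$ have total length at least $m$. For fixed $m$ these intervals are disjoint, because $h_k\le j_k-j_{k-1}$. So the number of pairs is at most
\[
\sum_{G\text{ a gap of }\Sigma}\ \sum_{m:\,Rm\ge|G|}\frac{|G|}{m}\le2R\,\#\Sigma .
\]
If $k$ occurs in $n_k$ pairs, then $h_k\le R^{n_k+1}m_0$. By the choice of $M$ and $M'$, it follows that
\[
\sum_k\log(1+h_k)\le2R\log R\cdot\#\Sigma+q\log(2Rm_0)\le\e w/4+C .
\]
Since $\sum_{h\ge0}(1+h)^{-2}<2$, there are at most $C2^qe^{\e w/2}$ possible sequences $(h_k)$ of length $q$. The number of records is thus at most
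\[
Ce^{\e w/2}\sum_{q\le w/M'+1}4^q\binom{w+q}{q}\le C'e^{\e w}.\qedhere
\]
\end{proof}

\noindent\textbf{Superposition.}
Every nonempty family of paths has \textbf{rank} at least $0$. It has rank at least $h+1$ if, for some $j$, it contains two subfamilies of rank at least $h$ on which $U_j$ takes two different constant values. This is the Strahler number of the tree formed by the family. The next lemma turns the bound of Proposition \ref{prop:sparse}, which is subexponential in the length, into a bound in terms of the weight.

\begin{lemma}\label{lem:rank}
For every $\e'\in(0,1)$ there is $\eta>0$ such that the following holds for every $N$ and all $m\ge m_1(\e',N)$. Let $\G$ be a family of paths of length $i+2m$ that agree up to time $i$. Suppose that on $(i,i+2m]$ the carry sequence of each path has weight at most $W$, and is the sum of a $(\delta/2,N)$-sparse sequence and a sequence of weight at most $\eta W$. Then the truncation of $\G$ at time $i+m$ has rank at most $\e'W$.
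\end{lemma}

\begin{proof}
Constants in this proof depend only on $\lam$. If $W<4/\e'$, then Lemma \ref{lem:dioph} shows that the truncation is a single path once $m$ is large. So assume that $W\ge4/\e'$ and that the rank exceeds $\e'W$. It is then at least $2h$, where $h=\lfloor\e'W/2\rfloor\ge\e'W/4$.

Applying the definition of rank twice gives four subfamilies of rank at least $2h-2$, ordered from left to right. The left pair is distinguished at one time and the right pair at another; let $j\le i+m$ be the earlier of the two. Then $U_j$ is constant on each of the two outer subfamilies, and the two values differ by some $E\ge2$. Put $x(U)=\lam^{i+2m}U_{i+2m}$. By \eqref{eq:shadow}, values of $x$ on these two subfamilies differ by between $(E-2\tau)\lam^j$ and $(E+2\tau)\lam^j$.

Repeating this inside the outer subfamilies, we find paths $U^\omega\in\G$, indexed by $\omega\in\{0,1\}^h$, and integers $\ell(\omega_1,\dots,\omega_{p-1})\le i+m$, such that
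\begin{equation}\label{eq:split}
|x(U^\omega)-x(U^{\omega'})|\asymp\lam^{\ell(\omega_1,\dots,\omega_{p-1})}\quad\text{if $\omega,\omega'$ first differ in bit $p$.}
\end{equation}

Let $k=\lceil\eta m/W\rceil$, so that $(k-1)W\le\eta m\le kW$. Choose $\omega^1,\dots,\omega^k\in\{0,1\}^h$ and integer shifts $t_1,\dots,t_k\in[0,m/2]$, uniformly and independently. Define
\[
\Xi=\lam^{-i-1}\sum_{u=1}^k\lam^{t_u}\bigl(S_{i+2m-t_u}(U^{\omega^u})-S_i\bigr)=\sum_{0\le j<2m}d_j\lam^j .
\]
Here $S_i$ is common to all of $\G$, and $(d_j)$ is the sum of the $k$ shifted and truncated carry sequences, which we call copies.

The copies seldom interfere, in two senses. First, call an entry of the sparse part of a copy \emph{bad} if the sparse parts of the other copies have total weight more than $\delta N/2$ within distance $N$ of it. Averaged over the other shifts, that weight is at most $C(k-1)WN/m\le C\eta N$. So an entry is bad with probability at most $C\eta$. After the bad entries are removed, the sparse parts add up to a $(\delta,N)$-sparse sequence. Thus $(d_j)$ is a $(\delta,N)$-sparse sequence plus an error of expected weight at most $C\eta kW$.

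Second, give bit $p$ of $\omega^u$ the position $t_u+\ell(\omega^u_1,\dots,\omega^u_{p-1})$. Call it \emph{crowded} if a bit of another copy has position within $A_0$ of it, where $A_0=A_0(\lam)$ is large. Since $h\le W$, the expected number of crowded bits is at most $C\eta kW$.

By Markov's inequality we can fix the shifts so that, for at least $2^{kh-1}$ tuples $(\omega^u)$, the weight of the error and the number of crowded bits are both at most $Q=C\eta kW$. We consider only these tuples. By \eqref{eq:count} and $m\le kW/\eta$, the error, the set of crowded bits and the values of those bits can together be specified in at most $\exp(C\eta\log(1/\eta)kW)$ ways.

Distinct tuples with the same specification give distinct values of $\Xi$. Indeed, by \eqref{eq:shadow} and \eqref{eq:twoplaces}, the difference of the two values in $\RR$ is
\[
g\lam^{-i-1}\sum_u\lam^{t_u}\bigl(x(U^{\omega^u})-x(U^{\tilde\omega^u})\bigr)+O(k\lam^{2m}).
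\]
In each copy where the tuples differ, the first differing bit is not crowded. So the positions of these bits are more than $A_0$ apart. By \eqref{eq:split} the largest term dominates, and the main part has modulus at least $c\lam^{3m/2}$. This exceeds the remainder for large $m$, since $k\le m$.

On the other hand, by \eqref{eq:twoplaces} all values of $\Xi$ lie in one ball of $F$ of radius $Ckr^{2m}$. This ball is covered by $m^{O(1)}$ balls of radius $r^{2m}$. For a fixed error, the values also lie in one translate of $V_{2m}(\delta,N)$. Proposition \ref{prop:sparse} therefore gives
\[
2^{\e'kW/4-1}\le2^{kh-1}\le\exp\bigl(C\eta\log(1/\eta)kW+o(m)\bigr).
\]
Only the term $o(m)$ depends on $N$, and it does not depend on $W$ or $\G$. Since $kW\ge\eta m$, this is impossible if $\eta$ is small in terms of $\e'$ and $m$ is large.
\end{proof}

\noindent\textbf{Use of the correlation dimension.}
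For a path of length $n$ let
\[
\Psi(U)=\sup\{|\widehat{\rho_0}(\xi)|^2:|\xi-U_n|\le1/2\}.
\]
Suppose $m$ divides $n$, and split $(0,n]$ into \emph{$m$-blocks} $I=(t,t+m]$. Let $\sigma_I$ be the law of $\sum_{0\le j<m}\lam^jZ_{n-t-m+j}$, and let $\psi_I(U)\le1$ be the supremum of $|\widehat{\sigma_I}(y)|^2$ over $|y-U_{t+m}|\le1$. Independence and \eqref{eq:shadow} give $\Psi(U)\le\prod_I\psi_I(U)$. We claim that for any vertex at time $t$,
\begin{equation}\label{eq:block}
\sum_{\text{extensions to time }t+m}\psi_I(U)\le C(\lam,A)\,e^{\phi(m)}.
\end{equation}
Put $L=\lam^{-m}$. The integers $U_{t+m}$ in question lie within $L$ of $y_0=LU_t$. So the sum is at most
\[
C\int\bigl(|\widehat{\sigma_I}(y)|^2+|\widehat{\sigma_I}'(y)|^2\bigr)e^{-\pi(y-y_0)^2/L^2}dy
\le CL\iint e^{-\pi L^2(x-x')^2}d\sigma_I(x)\,d\sigma_I(x').
\]
For the last inequality, expand the squares, integrate in $y$, and use that $\sigma_I$ has bounded support. Now \eqref{eq:block} follows from \eqref{eq:cs} and \eqref{eq:hyp}, since $\sigma_I$ is obtained from $\rho_{n-t-m}$ by moving mass by $O(1/L)$.

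\medskip\noindent\textbf{Summing over paths.}
Fix $0<\e<1/2$. We show that, for all $w\ge1$ and all multiples $n$ of a certain integer,
\begin{equation}\label{eq:goal}
\sum_{U:\,w(U)\le w}\Psi(U)\le C\exp\bigl(C_0\e\log(1/\e)w\bigr),
\end{equation}
where $C_0$ is absolute and $C$ does not depend on $n$ or $w$.

The constants are chosen in the following order. Take $N_0$ from Lemma \ref{lem:positions}. Take $\e'$ so small that there are at most $e^{\e w}$ ways to select at most $4\e'w$ out of $2N_0w$ objects and give each one of $\lfloor1+1/\lam\rfloor$ labels. Take $\eta$ from Lemma \ref{lem:rank}, and an integer $J\ge4N_0/(\eta\e')$. Finally choose integers $N_1,\dots,N_{J+1}$, each dividing the next, with $N_1\ge N_0$ and $\delta N_1/4\in\ZZ$. We require that $m=N_{p+1}$ is at least $m_1(\e',N_p)$ and makes the right side of \eqref{eq:block} at most $e^{\e\delta m}$. Let $n$ be a multiple of $N_{J+1}$.

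The \emph{excess} of a path on an interval $I$ is the positive part of its weight on $I$ minus $\delta|I|/4$. Let $\Phi_p$ be the sum of the excesses over all $N_p$-blocks. Then $w\ge\Phi_1\ge\Phi_2\ge\dots\ge0$, so $\Phi_p-\Phi_{p+1}\le w/J$ for some $p\le J$. Subdivide the families of Lemma \ref{lem:positions} according to the least such $p$. Let $\F$ be one of the resulting families, and put $N=N_p$ and $m=N_{p+1}$. From now on, blocks are $m$-blocks and branching times are taken in $\F$.

Let $U\in\F$. For each block $I$ except the last, let $I^+$ be the union of $I$ and the next block, and let $W_I$ be the weight of $U$ on $I^+$. Thus $\sum W_I\le2w$. We call $I$
\begin{itemize}
\item \emph{dense} if $W_I>\delta m/4$;
\item \emph{sparse} if it is not dense and the excesses of the $N$-blocks in $I^+$ add up to at most $\eta W_I$;
\item \emph{exceptional} otherwise.
\end{itemize}
There are at most $8w/(\delta m)$ dense blocks. If $I$ is not dense, both $m$-blocks in $I^+$ have excess zero, so
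\[
\sum_{I\text{ exceptional}}W_I\le2(\Phi_p-\Phi_{p+1})/\eta\le2w/(J\eta).
\]
By Lemma \ref{lem:positions}, an exceptional block contains at most $N_0(W_I+1)\le2N_0W_I$ branching times. Hence the exceptional blocks contain at most $\e'w$ branching times in all.

List, in order, the type and the value $W_I$ of each block other than the last that contains a branching time of $U$. We do not list the positions of these blocks. The list has at most $2\e w+2$ entries, so there are at most $C\exp(O(\e\log(1/\e))w)$ possible lists. Let $\F'\subset\F$ consist of the paths with a given list.

Consider the paths of $\F'$ through a vertex at the start of a block $I$ other than the last. They have the same earlier branching times. If one of them has a branching time in $I$, then they all do, so they all give $I$ the same type and the same $W_I$. If this type is sparse, then removing the excess of each $N$-block leaves a $(\delta/2,N)$-sparse sequence on $I^+$. By Lemma \ref{lem:rank}, the truncations of these paths at the end of $I$ then have rank at most $\e'W_I$.

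At each vertex of such a truncated family, \emph{prefer} a child whose subfamily has the largest rank. A step to any other child lowers the rank, so a path takes at most $\e'W_I$ non-preferred steps in $I$. (This is the mistake bound of Littlestone \cite{Li}.) At all remaining vertices, prefer any child that occurs in $\F'$.

Non-preferred steps occur only at branching times, and a path has at most $2N_0w$ of those. Outside its dense blocks, a path takes at most $2\e'w+\e'w+m$ non-preferred steps; the term $m$ accounts for the last block. Record their ordinal numbers among the branching times, and which child was taken at each. By the choice of $\e'$ there are at most $Ce^{\e w}$ records. Let $\F''\subset\F'$ consist of the paths with a given record.

For the paths of $\F''$ through a vertex at the start of a block $I$, either they all agree on $I$, or $I$ is dense for all of them. We use $\psi_I\le1$ in the first case and \eqref{eq:block} in the second. Induction from the last block to the first gives
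\[
\sum_{U\in\F''}e^{-\e\delta m\,\#\{\text{dense blocks of }U\}}\prod_I\psi_I(U)\le1 .
\]
Hence $\sum_{U\in\F''}\Psi(U)\le e^{8\e w}$. Adding over all $\F''$, $\F'$ and $\F$ proves \eqref{eq:goal}.

By \eqref{eq:weight}, the integrand in Theorem \ref{th:criterion} is at most $\Psi(U)e^{-\kappa'w(U)}$ when $|\xi-U_n|\le1/2$, where $\kappa'=\kappa/C(\lam)$. Choose $\e$ with $C_0\e\log(1/\e)<\kappa'/2$. Then \eqref{eq:goal} bounds $\sum_U\Psi(U)e^{-\kappa'w(U)}$ independently of $n$. Letting $n\to\infty$ completes the proof. \qed

\medskip\noindent\textbf{Deduction of Theorem \ref{th:main}.}
We allow more general digits, as Theorem \ref{th:general} requires. Let $X=\sum_{j\ge0}a^jX_j$ and $Y=\sum_{j\ge0}b^jY_j$, where the digits are independent and uniform on finite sets $\mathcal A$ and $\mathcal B$ respectively. Assume that each of the systems $\{ax+t\}_{t\in\mathcal A}$ and $\{bx+t\}_{t\in\mathcal B}$ has disjoint pieces, and that the dimensions $\gamma_1,\gamma_2$ of their attractors satisfy $\gamma_1+\gamma_2>1$. As before, $a$ is admissible and $\log b/\log a\notin\QQ$.

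We show that $X+sY$ has an $L^2$ density, with norm locally bounded in $s\ne0$. After affine changes of $X$ and $Y$, we may assume that $0,1\in\mathcal A$, and it suffices to give a uniform bound for $s\in(b,1]$.

The number $a^k$ is admissible for all large primes $k$. Indeed, powers of a non-integral algebraic number are non-integral, and a conjugate $a'\ne a$ satisfies $(a')^k=a^k$ for at most one prime $k$. Fix such a $k$ with $\lam=a^k<1/2$ and $\gamma'=(1-1/k)\gamma_1+\gamma_2>1$. Write $X=X'+X''$, where $X''=\sum_j\lam^jX_{kj}$. Since $0,1\in\mathcal A$, there is $\kappa>0$ with
\begin{equation}\label{eq:damping}
|\EE\,e^{2\pi i\xi X''}|^2\le\exp\Bigl(-\kappa\sum_{j\ge0}\|\lam^j\xi\|^2\Bigr).
\end{equation}
Moreover $X'+sY=\sum_j\lam^jZ_j$, where the variables
\[
Z_j=\sum_{0<u<k}a^uX_{kj+u}+\lam^{-j}\sum_{u\ge0:\ \lam^{j+1}<sb^u\le\lam^j}sb^uY_u
\]
are independent and uniformly bounded. By Plancherel's theorem and Theorem \ref{th:criterion}, it remains to check \eqref{eq:hyp} uniformly in $s$. This is the argument of \cite{PS,NPS}, which we recall.

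The measure $\rho_i$ is the law of $X'+s_iY$, where $s_i\in(b,1]$ and
\[
\log s_i\equiv\log s+i\log(1/\lam)\pmod{\log(1/b)} .
\]
Let $(\Delta_1,\Delta_2)$ be the difference of two independent copies of $(X',Y)$, and put
\[
G_m(s)=\lam^{-m}\,\EE\exp\bigl(-\pi\lam^{-2m}(\Delta_1+s\Delta_2)^2\bigr).
\]
This function is positive and continuous on $[b,1]$, and comparable to $\lam^{-m}\Cor(\rho_0,\lam^m)$. Conditioning on $Z_0,\dots,Z_{m-1}$ in both copies and using \eqref{eq:cs} gives
\[
G_{m+l}(s)\le CG_m(s)G_l(s_m).
\]
The law of $(X',Y)$ gives mass $O(t^{\gamma'})$ to discs of radius $t$, so
\[
\int_b^1G_m(s)\,ds\le C\,\EE|(\Delta_1,\Delta_2)|^{-1}\le C',
\]
independently of $m$. The map $\log s\mapsto\log s_m$ is an irrational rotation. Weyl's theorem, which is uniform in the starting point, and Jensen's inequality now give
\[
\limsup_{l\to\infty}\ \sup_s\ l^{-1}\log G_{ml}(s)\le C'' ,
\]
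again independently of $m$. Therefore $\limsup_n\sup_sn^{-1}\log G_n(s)\le C''/m$ for every $m$. This proves \eqref{eq:hyp}, and with it Theorem \ref{th:main}. \qed

\section{Remaining proofs}\label{sec:remaining}

\begin{proof}[Proof of Theorem \ref{th:general}]
For a large prime $k$, take a maximal disjoint family of level $k$ cylinder intervals of $K$. It generates a subset of $K$ with disjoint pieces and admissible ratio $a^k$, whose dimension tends to $\dim(K)$ as $k\to\infty$.

By \cite[Proposition 6 and the proof of Theorem 2]{PS}, there are compositions of the maps defining $K'$ that have a common ratio $b$, map the convex hull of $K'$ to disjoint intervals, and generate a set of dimension arbitrarily close to $\dim(K')$. By iterating, we may take $b$ positive and as small as we wish. If $\log b/\log a$ is rational, compose each map with the square of $r_1'x+t_1'$. This makes the ratio of logarithms irrational, and changes the dimension arbitrarily little.

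The general form of Theorem \ref{th:main} proved above applies to these two subsets of $K$ and $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:slices}]
Let $\mu=\mu_a\times\mu_b$, $\gamma=\dim(C_a)+\dim(C_b)$ and $\Pi(x,y)=x+sy$. Let $f$ be the density of $\Pi\mu$. Let $\mathcal Q_n$ be the family of cylinder rectangles of size $a^n\times b^{n'}$, where $ba^n<b^{n'}\le a^n$. By self-similarity and the uniform bound in Theorem \ref{th:main}, for $Q\in\mathcal Q_n$ the measure $\Pi(\mu|_Q)$ has a density $f_Q$ with $\|f_Q\|_2^2\le C\mu(Q)^2a^{-n}$. Hence, for $0<\sigma<\gamma-1$,
\[
\int\sum_na^{-n\sigma}\sum_{Q\in\mathcal Q_n}f_Q(t)^2\,dt\le C\sum_na^{n(\gamma-1-\sigma)}<\infty .
\]
For almost every $t$ with $f(t)>0$, the conditional measure $\mu_t$ on $\Pi^{-1}(t)$ satisfies $\mu_t(Q)=f_Q(t)/f(t)$ for all $Q$. Distinct members of $\mathcal Q_n$ are at distance at least $ca^n$, so $\mu_t$ has finite $\sigma$-energy. Letting $\sigma\uparrow\gamma-1$ gives the lower bound. The upper bound holds for almost every $t$ by \cite[Theorem 7.7]{Ma}, since $C_a\times C_b$ has finite $\gamma$-dimensional Hausdorff measure.
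\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
We combine the dilations used in \cite{NPS} with the inequality $\frac12+\frac13<1$. The same gap has been exploited in Erd\H{o}s's problem on sums of distinct powers of $3$ and $4$ (see \cite{HM} for that problem), and we claim no novelty for this mechanism.

Let $E=\frac12C_{1/3}\subset[0,\frac12]$ and $E'=\frac13C_{1/4}\subset[0,\frac13]$. These consist of numbers with digits $0$ and $1$ in bases $3$ and $4$, so $3^nE\subset\ZZ+E$ and $4^mE'\subset\ZZ+E'$. Since $\log4/\log3$ is irrational, the set of $t>0$ with $|3^nt-4^m|<1/10$ for infinitely many pairs of positive integers $(n,m)$ is a dense $G_\delta$. For each such pair,
\[
3^n(E+tE')\subset\ZZ+\bigl[-\tfrac1{30},\tfrac56+\tfrac1{30}\bigr].
\]
So $E+tE'$ misses a tenth of every interval of length $3^{-n}$, for infinitely many $n$. It therefore has no density points. Take $s=2t/3$.
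\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bernoulli}]
The $2^n$ numbers $\sum_{0\le j<n}\omega_ja^{-j}$ are distinct and lie in an interval of length $O(a^{-n})$. If $1/a$ were Pisot or Salem, taking norms would show that they are $n^{-O(1)}$-separated. This is impossible because $1/a<2$. So $a$ is admissible.

Choose a prime $k$ such that $\lam=a^k<1/2$ is admissible and $2^{k-1}\lam>1$. Up to an affine map, $\nu_a$ is the law of $X''+\sum_j\lam^jZ_j$, where $X''=\sum_j\lam^j\omega_{kj}$ satisfies \eqref{eq:damping} and $Z_j=\sum_{0<u<k}a^u\omega_{kj+u}$. Let $\rho$ be the law of $\sum_j\lam^jZ_j$.

We use the following case of \cite[Theorem 1.11]{Sh19}. Suppose that the $Z_j$ are independent and uniform on a fixed set of $M$ points, and that for some $R$ and infinitely many $n$ the $M^n$ sums $\sum_{j<n}\lam^jZ_j$ are distinct and $\lam^{Rn}$-separated. Then
\[
\lim_{t\to0}\frac{\log\Cor(\rho,t)}{\log t}=\min\Bigl(1,\frac{\log M}{\log(1/\lam)}\Bigr).
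\]
Here $M=2^{k-1}$, and the separation follows from the hypothesis on $a$ and Liouville's inequality. The limit equals $1$, so \eqref{eq:hyp} holds. Theorem \ref{th:criterion} and \eqref{eq:damping} show that $\widehat{\nu_a}\in L^2$. The last assertion follows from the rational root theorem.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:remarks}

\begin{enumerate}
\item \textbf{The remaining parameters}. Theorem \ref{th:main} does not settle the positive measure conjecture when neither $a$ nor $b$ is admissible. In particular, we do not decide whether $\leb(C_{1/3}+C_{1/4})>0$. By Proposition \ref{prop:null}, a proof would have to use some property of the dilation $s=1$. Does Theorem \ref{th:main} hold whenever $1/a$ is not Pisot?

\item \textbf{Interior}. We do not know whether the sums in Theorem \ref{th:main} contain intervals. For Bernoulli convolutions, a standard argument gives more regularity in part of the range. If $a\in(1/\sqrt2,1)$ is rational, then $\nu_a$ is the convolution of two dilates of $\nu_{a^2}\in L^2$, so it has a continuous density.

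\item \textbf{Effectivity}. The constant in \eqref{eq:evertse} is ineffective, so our proof gives no numerical lower bound for $\leb(C_a+C_b)$. An effective version of Lemma \ref{lem:dioph} would be a first step towards one.
\end{enumerate}

\end{document}
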